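\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
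\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Smooth classification of Anosov diffeomorphisms]{Smooth classification of Anosov diffeomorphisms by numerical invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when Anosov diffeomorphisms of a torus can be classified up to smooth conjugacy by numerical invariants. A complete Borel invariant exists on $\T^d$ if and only if $d\leq 3$, and in every dimension we find exactly which homotopy classes admit one. On an arbitrary closed manifold, smooth conjugacy of Anosov diffeomorphisms is an essentially countable Borel equivalence relation.
\end{abstract}

\maketitle

\section{Introduction}

Given a closed connected manifold $M$, let $\Diff(M)$ be its group of $C^\infty$ diffeomorphisms, with the $C^\infty$ topology, and let $\An(M)$ be the open subset of Anosov diffeomorphisms. Two maps $f,g\in\An(M)$ are \emph{smoothly conjugate}, written $f\sim g$, if
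\[
g=h\circ f\circ h^{-1}\quad\text{for some } h\in\Diff(M).
\]
A \emph{complete numerical invariant} on a set $X\subset\An(M)$ is a Borel function $J\colon X\to\R$ such that $J(f)=J(g)$ if and only if $f\sim g$. All uncountable Polish spaces are Borel isomorphic, so this notion includes invariants which are countable lists of numbers, matrices or continuous functions.

By structural stability, $\An(M)$ has only countably many topological conjugacy classes. Smooth conjugacy is much finer, because it preserves the derivatives of the return maps at periodic points, up to linear conjugacy. A basic problem is to find a complete system of moduli for it.

On $\T^2$ the periodic data form such a system, by the work of de la Llave, Marco and Moriy\'on (see \cite{Llave}), and Cawley \cite{Cawley} described the corresponding Teichm\"uller space in the $C^{1+\text{H\"older}}$ category. On $\T^3$ the analogous statement was conjectured by Gogolev \cite{Gogolev}; see \cite{MRPM} for recent progress. In higher dimensions, periodic data are used to recognize the diffeomorphisms which are conjugate to an irreducible linear map \cite{DG,KaSa,Wang}.

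However, de la Llave \cite{Llave} showed that periodic data are not sufficient on $\T^d$ for $d\geq4$, and Gogolev \cite{Gogolev} extended his examples to all reducible linear parts. Near de la Llave's examples on $\T^4$, Gogolev found additional moduli which complete the periodic data for $C^{1+\text{H\"older}}$ conjugacy, and Gogolev and Leguil \cite{GL} proved that generic maps are locally rigid. These results concern the regularity of a conjugacy in a prescribed homotopy class, and they leave open whether complete moduli exist in general.

Questions of this kind can be decided with descriptive set theory (see \cite{Foreman} for a survey). Foreman and Gorodetski \cite{FG} ruled out complete numerical invariants for general diffeomorphisms in dimension at least two, and Kunde \cite{Kunde} did so for smooth conjugacy of circle diffeomorphisms. Their examples are far from being Anosov.

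Here we decide the existence of complete numerical invariants for Anosov diffeomorphisms in every homotopy class of every torus, and we bound the complexity of the problem on every manifold.

The results are stated in \S\ref{sec:main}, and \S\ref{sec:prelim} collects the known facts that we use. Section~\ref{sec:bounds} contains our main tool, an a priori estimate for conjugacies. The bound on the complexity is derived from it in \S\ref{sec:countable}. The invariants are constructed in \S\ref{sec:tame}, and the obstructions in \S\S\ref{sec:wild}--\ref{sec:hyperfinite}.

\subsection{Main results}
\label{sec:main}

We write $E_0$ for eventual equality on $\{0,1\}^{\N}$; the rest of the terminology is recalled in \S\ref{sec:borel}.

\begin{theorem}
\label{thm:dimension}
If $\dim M\leq3$, then $\An(M)$ has a complete numerical invariant. If $d\geq4$, then $\An(\T^d)$ has none, and $E_0$ is Borel reducible to smooth conjugacy on $\An(\T^d)$.
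\end{theorem}

This follows from a more precise statement. For a hyperbolic matrix $A\in\GL_d(\Z)$, let $\An_A$ be the open and closed subset of $\An(\T^d)$ formed by the maps homotopic to $A$.

\begin{definition}
The matrix $A$ is \emph{tame} if its characteristic polynomial is irreducible over $\Q$, or is a product of distinct irreducible polynomials each of which defines a number field with unit group of rank one.
\end{definition}

By Dirichlet's unit theorem, the fields in the second alternative are the real quadratic fields, the cubic fields with exactly one real embedding, and the totally imaginary quartic fields.

\begin{theorem}
\label{thm:dichotomy}
Let $A\in\GL_d(\Z)$ be hyperbolic.
\begin{enumerate}
\item[(i)] If $A$ is tame, then $\An_A$ has a complete numerical invariant, which can be chosen lower semicontinuous.
\item[(ii)] If $A$ is not tame, then no neighborhood of $A$ has a complete numerical invariant. Neither does the set of real-analytic maps in such a neighborhood.
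\end{enumerate}
\end{theorem}

The simplest instance of (ii) is explicit. Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $w$ be an eigenvector for its eigenvalue $\lambda>1$. For small $\eps>0$ and $t\in(0,1)$, define $f_t$ on $\T^2\times\T^2$ by
\[
f_t(x,y)=\big(Bx+\eps\cos(2\pi x_1)\,w,\ By+\eps t\cos(2\pi x_1)\,w\big).
\]
Then $f_t\sim f_s$ whenever $t-s$ lies in the dense group $\Z+\Z\lambda$, but each $f_t$ is smoothly conjugate to only countably many $f_s$.

The failure of classification always comes from an equivalence relation with countable classes:

\begin{theorem}
\label{thm:countable}
For every $M$, the relation $\sim$ is an $F_\sigma$ subset of $\An(M)\times\An(M)$, and it is Borel bireducible with a countable Borel equivalence relation. For $M=\T^d$ with $d\geq6$, it is not Borel reducible to $E_0$.
\end{theorem}

No transitivity, bunching or volume preservation is assumed, and Theorem~\ref{thm:dichotomy}(i) is not perturbative. Its invariant encodes the closure of the conjugacy class. We do not claim that it can be computed from periodic data.

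The strategy is as follows. We first show that smooth conjugacies which are equicontinuous along an expanding foliation have bounded derivatives of all orders along it. Hence uniform limits of smooth conjugacies are smooth, and it only remains to understand the countable group of topological symmetries of $f$. Suppose that $h_nfh_n^{-1}\to f$. After composing $h_n$ with suitable powers of $f$ and taking limits, we obtain smooth retractions of the unstable leaves. When $A$ is tame, these retractions split the leaves finely enough to show that the conjugacy class of $f$ is locally closed. When $A$ is not tame, the centralizer of $A$ acts non-discretely on a family of skew products of de la Llave's type.

\section{Preliminaries and notations}
\label{sec:prelim}

Throughout the paper, smooth means $C^\infty$. We fix a smooth embedding $M\subset\R^D$.

\subsection{Topological conjugacies}
\label{sec:top}

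We use the following classical facts; see \cite{KH} for the first two.

\begin{itemize}
\item[(t1)] Each $f\in\An(M)$ has an open neighborhood $\cU\subset\An(M)$ with a continuous map $g\mapsto S_g$ from $\cU$ to $\Homeo(M)$ such that $S_gf=gS_g$, $S_f=\mathrm{id}$, and each $S_g$ is homotopic to the identity.
\item[(t2)] By expansiveness, distinct topological conjugacies between two given Anosov diffeomorphisms are at a uniform distance bounded away from zero. In particular, there are only countably many of them.
\item[(t3)] Each $f\in\An(\T^d)$ lies in $\An_A$ for some hyperbolic $A$, and $Hf=AH$ for a homeomorphism $H$ homotopic to the identity \cite{Franks,Manning}. Every homeomorphism commuting with $A$ has the form $x\mapsto Cx+p$, where $C$ is in the centralizer $Z(A)$ of $A$ in $\GL_d(\Z)$ and $p$ is in the finite group $\Fix(A)$ \cite{AP}.
\item[(t4)] If $1\le\dim M\leq3$ and $\An(M)\neq\emptyset$, then $M$ is homeomorphic, and hence diffeomorphic, to $\T^2$ or $\T^3$ \cite{Franks,Newhouse}.
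\end{itemize}

\subsection{Foliations with uniformly smooth leaves}
\label{sec:foliations}

Let $W$ be a topological foliation of $M$ with $\ell$-dimensional leaves, and let $\D$ be the closed unit ball of $\R^\ell$. We say that $W$ has \emph{uniformly smooth leaves} if there are smooth embeddings $\iota_x\colon\D\to M$, $x\in M$, called \emph{charts}, such that:
\begin{itemize}
\item $\iota_x(0)=x$, and $\iota_x(\D)$ is a neighborhood of $x$ in its leaf;
\item the $\iota_x$ are bounded in each $C^r$ norm, and $|D\iota_x\,w|\geq c|w|$ for a constant $c>0$.
\end{itemize}
The stable and unstable foliations of $f\in\An(M)$ have this property. By the stable manifold theorem \cite{HPS}, the bounds are uniform on compact subsets of $\An(M)$, and the local leaves depend continuously on $(x,f)$ in the $C^\infty$ topology.

Consider a family of maps $\phi$ with values in $M$, each defined on a leaf or a union of leaves. It is \emph{uniformly smooth along $W$} if the maps $\phi\circ\iota_x$, with $x$ in the domain of $\phi$, are smooth and bounded in each $C^r$ norm. It is \emph{equicontinuous along $W$} if these maps have a common modulus of continuity. Neither notion depends on the charts. By the Arzel\`a--Ascoli theorem, the local leaves of $W$ vary continuously in the $C^\infty$ topology. Therefore bounds on leafwise derivatives pass to locally uniform limits, even when the leaf varies.

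We need Journ\'e's lemma \cite{Journe}. Its estimates are local and depend only on the bounds in its hypotheses, and we use it in the following customary form.

\begin{lemma}[Journ\'e]
\label{lem:journe}
Let $W,W',W''$ have uniformly smooth leaves, where $W$ may consist of the single leaf $M$. Suppose that $W'$ and $W''$ subfoliate $W$, and that $TW=TW'\oplus TW''$. If a family of continuous maps $M\to M$ is uniformly smooth along $W'$ and along $W''$, then it is uniformly smooth along $W$.
\end{lemma}

\subsection{Borel equivalence relations}
\label{sec:borel}

Let $E$ and $E'$ be equivalence relations on standard Borel spaces. Then $E$ is \emph{Borel reducible} to $E'$ if there is a Borel map $\sigma$ with $xEy\Leftrightarrow\sigma(x)E'\sigma(y)$. They are \emph{bireducible} if each is reducible to the other. A Borel equivalence relation is \emph{countable} if its classes are countable, and \emph{hyperfinite} if it is the union of an increasing sequence of Borel equivalence relations with finite classes. We shall use these results:

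\begin{itemize}
\item[(b1)] If an equivalence relation on a Polish space has closed classes, and saturations of open sets are Borel, then some Borel map selects one point from each class \cite[Theorem 12.16]{Kechris}.
\item[(b2)] If a Borel equivalence relation is not Borel reducible to equality on $\R$, then $E_0$ is Borel reducible to it \cite{HKL}.
\item[(b3)] A countable Borel equivalence relation which is Borel reducible to $E_0$ is hyperfinite, and so are its Borel subrelations \cite{DJK}.
\item[(b4)] The orbit relation of a countable dense subgroup of $\SL_2(\R)$, acting on $\SL_2(\R)$ by left translations, is not amenable for Haar measure, and so is not hyperfinite \cite{CG,Zimmer}.
\end{itemize}

Our invariants come from a standard criterion, which goes back to Glimm and Effros \cite{Effros}.

\begin{lemma}
\label{lem:effros}
Let a group act by homeomorphisms on a Polish space $X$, and suppose that all orbits are $G_\delta$ sets. Then the orbits are the level sets of a lower semicontinuous function $J\colon X\to\R$.
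\end{lemma}

\begin{proof}
Let $(O_i)_{i\geq1}$ be a basis of the topology, and let $J(x)$ be the sum of $3^{-i}$ over those $i$ for which the orbit of $x$ meets $O_i$. Each of these conditions is open in $x$, so $J$ is lower semicontinuous. The number $J(x)$ determines the closure of the orbit of $x$. Two orbits with the same closure are dense $G_\delta$ subsets of it, so they coincide by Baire's theorem.
\end{proof}

\section{Bounding the Derivatives of a Conjugacy}
\label{sec:bounds}

The conjugacy equation contracts derivatives of high order along unstable leaves. This is the mechanism behind de la Llave's bootstrap of regularity \cite{Llave}. We combine it with an interpolation inequality of Landau--Kolmogorov type, which shows that equicontinuity controls all the nonlinear terms.

\begin{lemma}
\label{lem:estimate}
Let $\mathcal F$ be a family of smooth maps $\D\to\R^D$ with a common nondecreasing modulus of continuity $\omega$, and suppose that
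\[
\mu_j:=\sup_{\phi\in\mathcal F}\ \sup_{\D}\norm{D^j\phi}<\infty,\quad\forall j\geq1.
\]
Assume that every $\phi\in\mathcal F$ can be written as $\phi=G\circ\phi'\circ\tau$, where $\phi'\in\mathcal F$, and where $\tau\colon\D\to\D$ and $G\colon\R^D\to\R^D$ are smooth maps satisfying
\[
\norm{D\tau}\leq\tfrac12,\qquad \norm{D^j\tau}\leq K_j,\qquad\norm{D^jG}\leq K_j,\quad\forall j\geq1.
\]
Then each $\mu_r$ is bounded by a constant depending only on $r,\ell,D,\omega$ and $(K_j)$.
\end{lemma}

\begin{proof}
We write $C$ for constants depending only on $r,\ell,D$ and $(K_j)$. For $a\in\D$ and $0<\delta\leq1$, the set $\D\cap B(a,\delta)$ contains a ball of radius $\delta/2$. On this set, the Taylor polynomial of degree $r-1$ of $\phi-\phi(a)$ at $a$ is bounded by $\omega(\delta)+\delta^r\mu_r$. After rescaling, the equivalence of norms on polynomials of degree less than $r$ gives
\begin{equation}
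\label{eq:interpolation}
\mu_j\leq C\big(\delta^{-j}\omega(\delta)+\delta^{r-j}\mu_r\big),\quad 1\leq j<r.
\end{equation}
In particular, it suffices to treat large $r$. Fix $r\geq2$ with $2^{-r}K_1\leq1/2$, and write $\mu_r=s^r$. We may assume $s\geq1$. Taking $\delta=\eta/s$ in \eqref{eq:interpolation}, with $0<\eta\leq1$, we get
\[
\mu_j\leq\eps(s)\,s^j\quad(1\leq j<r),\qquad
\eps(s):=C\inf_{0<\eta\leq1}\big(\eta^{-r}\omega(1/s)+\eta\big).
\]
Since $\eps(s)\to0$ as $s\to\infty$, we may also assume $\eps(s)\leq1$.

Now differentiate $\phi=G\circ\phi'\circ\tau$ exactly $r$ times. The only term containing $D^r\phi'$ is $DG\cdot D^r\phi'(D\tau,\dots,D\tau)$, and its norm is at most $2^{-r}K_1s^r\leq s^r/2$. Every other term is bounded by $C\mu_{j_1}\cdots\mu_{j_l}$, where $l\geq1$, $1\leq j_i<r$ and $\sum j_i\leq r$. Hence it is bounded by $C\eps(s)s^r$. Taking the supremum over $\phi$ yields
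\[
s^r\leq\tfrac12s^r+C\eps(s)s^r.
\]
As $s$ is finite, $\eps(s)\geq1/(2C)$. This bounds $s$.
\end{proof}

\begin{proposition}
\label{pro:apriori}
Let $f\in\An(M)$ and $g\in\Diff(M)$. Let $W$ be an $f$-invariant foliation with uniformly smooth leaves which subfoliates the unstable foliation. Let $\mathcal P$ be a family of maps from leaves of $W$ to $M$ which is uniformly smooth along $W$ and invariant under $\phi\mapsto g^{-1}\circ\phi\circ f$.

Then the $C^r$ norms of the maps $\phi\circ\iota_x$, $\phi\in\mathcal P$, have bounds depending only on a common modulus of continuity of these maps, on the bounds for the charts, on the hyperbolicity constants of $f$, and on bounds for the derivatives of $f^{-1}$ and $g$.
\end{proposition}

\begin{proof}
In the leaf metric, $\iota_x(\D)$ has bounded diameter and contains the ball of radius $c$ about $x$. So there is $q\geq1$ such that all the maps
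\[
\tau_x:=\iota_{f^{-q}(x)}^{-1}\circ f^{-q}\circ\iota_x\colon\D\to\D
\]
are defined and satisfy $\norm{D\tau_x}\leq1/2$. Their higher derivatives are bounded uniformly in $x$. Extend $g^q$ to a compactly supported map $G\colon\R^D\to\R^D$, using a fixed tubular neighborhood and cutoff function. For $\phi\in\mathcal P$, the map $\phi':=g^{-q}\circ\phi\circ f^q$ is in $\mathcal P$, and
\[
\phi\circ\iota_x=G\circ(\phi'\circ\iota_{f^{-q}(x)})\circ\tau_x.
\]
Thus Lemma~\ref{lem:estimate} applies.
\end{proof}

\begin{proposition}
\label{pro:closed}
Suppose that $f_n\to f$ and $g_n\to g$ in $\An(M)$. Let $h_n\in\Diff(M)$ satisfy $h_nf_n=g_nh_n$ and converge uniformly to a homeomorphism $h$. Then $h\in\Diff(M)$.
\end{proposition}

\begin{proof}
For each $n$, apply Proposition~\ref{pro:apriori} to the restrictions of $h_n$ to the unstable leaves of $f_n$. The $h_n$ are equicontinuous, so the resulting bounds do not depend on $n$. Passing to the limit, we see that $h$ is uniformly smooth along the unstable foliation of $f$. Reversing time gives the same along the stable foliation, so $h$ is smooth by Lemma~\ref{lem:journe}. The same argument applies to $h_n^{-1}\to h^{-1}$.
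\end{proof}

\section{Reducing to a Countable Relation}
\label{sec:countable}

In this section we prove the first assertion of Theorem~\ref{thm:countable}. Cover $\An(M)$ by countably many open sets $\cU_i$ as in (t1), with centers $f_i$ and conjugacies $S^i_g$.

For $g\in\cU_i$ and $g'\in\cU_j$, we have $g\sim g'$ if and only if
\begin{equation}
\label{eq:marking}
S^j_{g'}\circ z\circ(S^i_g)^{-1}\in\Diff(M)
\end{equation}
for one of the countably many topological conjugacies $z$ from $f_i$ to $f_j$. For fixed $z$, condition \eqref{eq:marking} is closed in $\cU_i\times\cU_j$ by Proposition~\ref{pro:closed}. Hence $\sim$ is $F_\sigma$.

Define an equivalence relation on $\cU_j$ by
\[
g\approx_jg'\iff S^j_{g'}\circ(S^j_g)^{-1}\in\Diff(M).
\]
It is closed and contained in $\sim$. For fixed $g$ and $z$, any two solutions $g'$ of \eqref{eq:marking} are $\approx_j$-equivalent. So each smooth conjugacy class contains only countably many $\approx_j$-classes.

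We claim that the $\approx_j$-saturation of an open set $O\subset\cU_j$ is open. Let $g\in O$ and $g\approx_jg'$, and put $h=S^j_{g'}(S^j_g)^{-1}$. If $g_1'$ is close to $g'$, then $g_1:=h^{-1}g_1'h$ is close to $g$, and so lies in $O$. The homeomorphism $(S^j_{g_1'})^{-1}hS^j_{g_1}$ commutes with $f_j$ and is close to the identity. By (t2) it is the identity. Thus $g_1\approx_jg_1'$, which proves the claim.

By (b1), there is a Borel selector $\sigma_j\colon\cU_j\to\cU_j$ for $\approx_j$. The set $Y:=\bigcup_j\Fix(\sigma_j)$ is Borel and meets each smooth conjugacy class in a countable set. Sending $g$ to $\sigma_j(g)$, where $j$ is the first index with $g\in\cU_j$, reduces $\sim$ to its restriction to $Y$. The inclusion of $Y$ is a reduction in the other direction. \qed

\section{Constructing a Complete Invariant Assuming $A$ is Tame}
\label{sec:tame}

Let $A$ be tame. Its characteristic polynomial has no repeated roots, so $Z(A)\subset\Q[A]$. We first choose a subgroup $\Gamma$ of finite index in $Z(A)$.

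In the \emph{irreducible case} we take $\Gamma=Z(A)$. In the \emph{reducible case}, write $\R^d=\bigoplus_iU_i$, where the $U_i$ are the rational invariant subspaces given by the irreducible factors. Let $\Gamma$ consist of those $C\in Z(A)$ for which there are integers $a_i$ with
\[
C|_{U_i}=A^{a_i}|_{U_i},\quad\forall i.
\]
Every element of $Z(A)$ restricts to a unit of the ring of integers of the field $\Q[A|_{U_i}]$. This unit group has rank one, and $A|_{U_i}$ has infinite order in it. Hence $\Gamma$ has finite index.

Theorem~\ref{thm:dichotomy}(i) will follow from the next result.

\begin{proposition}
\label{pro:recurrence}
Let $f\in\An_A$, and let $h_n\in\Diff(\T^d)$ have linear parts $C_n\in\Gamma$. Suppose that $f_n:=h_nfh_n^{-1}\to f$, and let $S_n:=S_{f_n}$ be given by (t1). Then $S_n\in\Diff(\T^d)$ for infinitely many $n$.
\end{proposition}

In the proof we obtain translations as limits of symmetries which neither expand nor contract a given direction. This idea comes from the rigidity theory of higher rank actions \cite{KS}. When all $f_n$ equal $f$, the linearization we obtain in the irreducible case is contained in the theorem of Rodriguez Hertz and Wang \cite{RHW}. Here the $h_n$ need not commute with $f$, and Proposition~\ref{pro:apriori} takes the place of the group action.

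\subsection{Passing to the linear model}

Let $H$ be as in (t3). Until the end of \S\ref{sec:endproof}, $M$ denotes the topological group $\T^d$ with the smooth structure which makes $H\colon\T^d\to M$ a diffeomorphism. We transport $f,f_n,h_n,S_n$ to $M$ by $H$ and keep their names. Thus $f=A$ is an Anosov diffeomorphism of $M$, and its stable and unstable leaves are the cosets of the linear spaces $E^s$ and $E^u$. Other affine maps are, a priori, only homeomorphisms of $M$.

The map $S_n^{-1}h_n$ commutes with $A$. By (t3), after passing to a subsequence,
\begin{equation}
\label{eq:affine}
h_n(x)=S_n(C_nx+p),
\end{equation}
with $p\in\Fix(A)$ independent of $n$. Our goal is to show that, along a further subsequence,
\begin{equation}
\label{eq:goal}
C_m^{-1}C_n\colon M\to M\ \text{ is smooth for all } m,n.
\end{equation}

In the irreducible case, \eqref{eq:goal} is clear if infinitely many $C_n$ lie in one coset of $\langle A\rangle$. So we assume that they lie in pairwise distinct cosets.

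In the reducible case, let $a_i(n)$ be the exponents of $C_n$. We pass to a subsequence along which each difference $a_i(n)-a_j(n)$ is constant, tends to $+\infty$, or tends to $-\infty$. We put $i$ and $j$ in the same \emph{block} if the difference is constant. For a block $I$, let $U_I=\bigoplus_{i\in I}U_i$, and let $\Theta_I$ be the subtorus tangent to $\bigoplus_{i\notin I}U_i$.

\subsection{Smooth retractions of the leaves}

A nonzero $A$-invariant subspace $V\subset E^u$ is \emph{admissible} if the foliation $W_V$ by the cosets $x+V$ has uniformly smooth leaves in $M$. For instance, $E^u$ is admissible.

Fix an admissible $V$. The algebra $\cR:=\R[A|_V]$ is a product of copies of $\R$ and $\C$, and it contains the restrictions of the $C_n$. For $x,y\in M$ and $L\in\cR$, define
\[
\Phi^L_{x,y}\colon x+V\to y+V,\qquad\Phi^L_{x,y}(x+v)=y+Lv.
\]
This makes sense because $E^u\cap\Z^d=\{0\}$. Let $\cS$ be the set of triples $(x,y,L)$ such that the family $\{\Phi^L_{A^jx,A^jy}:j\in\Z\}$ is uniformly smooth along $W_V$.

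\begin{lemma}
\label{lem:triples}
The set $\cS$ has the following properties.
\begin{enumerate}
\item[(a)] It contains $(x,A^jx,A^j|_V)$ for all $x$ and $j$. If it contains $(x,y,L)$ and $(y,z,L')$, then it contains $(x,z,L'L)$.
\item[(b)] For $(x,y,L)\in\cS$, the leafwise derivatives of $\Phi^L_{x,y}$ have bounds which depend on the triple only through an upper bound for $\norm L$. The set $\cS$ is closed.
\item[(c)] Let $B_n=C_nA^{m_n}$ with $m_n\in\Z$. If $B_n|_V\to L$, $x_n\to x$ and $B_nx_n+p\to y$ along a subsequence, then $(x,y,L)\in\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (a) follows from the chain rule.

A short path in a leaf of $W_V$ has small diameter in $M$, and $M$ has the topology of $\T^d$. So the endpoints of the path differ by a small vector of $V$. It follows that the maps $\Phi^L_{x,y}$ with $\norm L$ bounded are equicontinuous along $W_V$. Moreover,
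\[
A^{-1}\circ\Phi^L_{Ax,Ay}\circ A=\Phi^L_{x,y}.
\]
Proposition~\ref{pro:apriori}, with $f=g=A$, gives the bounds in (b). They pass to limits, so $\cS$ is closed.

For (c), put $k_n=h_n\circ A^{m_n}$. This is a smooth map of $M$, and $k_nA=f_nk_n$. By \eqref{eq:affine},
\[
k_n(z+v)=S_n(B_nz+p+B_nv),\quad\forall z\in M,\ \forall v\in V.
\]
Along the subsequence, $B_n|_V$ is bounded and $S_n\to\mathrm{id}$, so the $k_n$ are equicontinuous along $W_V$. Applying Proposition~\ref{pro:apriori} to each $k_n$, we see that they are uniformly smooth along $W_V$, with bounds independent of $n$. Finally, since $Ap=p$, for each $j$ we have $k_n(A^jx_n+v)\to A^jy+Lv$, locally uniformly in $v$. This proves (c).
\end{proof}

To choose the base points in (c), we use the following observation.

\begin{lemma}
\label{lem:weyl}
Let $B_n$ be automorphisms of a torus $\Theta$. Suppose that, for every nontrivial character $\chi$, the sequence $\chi\circ B_n$ takes each value only finitely often. Then for every $\theta\in\Theta$ there are $\theta_n\to0$ with $B_n\theta_n\to\theta$.
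\end{lemma}

\begin{proof}
Each nontrivial character of $\Theta\times\Theta$ has integral zero over the graph of $B_n$ for all large $n$. So the graphs equidistribute in $\Theta\times\Theta$, and their distance to $(0,\theta)$ tends to zero.
\end{proof}

\begin{lemma}
\label{lem:idempotent}
There are a nonzero idempotent $\pi\in\cR$ and a subtorus $\Theta$ such that
\[
(x,x+\theta,\pi)\in\cS,\quad\forall x\in M,\ \forall\theta\in\Theta.
\]
In the irreducible case $\Theta=\T^d$. In the reducible case there is a block $I$ such that $\Theta=\Theta_I$ and $\pi V\subset U_I$.
\end{lemma}

\begin{proof}
\emph{Irreducible case.} Since $A$ expands $V$, for each nonzero $L\in\cR$ there is $m\in\Z$ with $1\leq\norm{LA^m}\leq\norm A$. Normalize $B_n=C_nA^{m_n}$ on $V$ in this way, and take a subsequence along which $B_n|_V\to L_0\neq0$.

The $B_n$ are distinct elements of the field $\Q[A]$, so their differences are invertible over $\Q$. Hence Lemma~\ref{lem:weyl} applies on $\T^d$. Given $x$ and $y$, take a further subsequence with $B_nx+p\to y_0$, and choose $\theta_n\to0$ with $B_n\theta_n\to y-y_0$. Lemma~\ref{lem:triples}(c), with $x_n=x+\theta_n$, gives $(x,y,L_0)\in\cS$. Thus
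\[
\Sigma:=\{L\in\cR:(x,y,L)\in\cS\text{ for all }x,y\in M\}
\]
contains a nonzero element. By Lemma~\ref{lem:triples}, $\Sigma$ is a closed multiplicative semigroup, stable under multiplication by $A^{\pm1}$.

Choose $L\in\Sigma\setminus\{0\}$ of minimal rank, and let $\pi$ be the idempotent with $\pi\cR=L\cR$. Normalize the powers of $L$ as above, obtaining $L^jA^{q_j}\in\Sigma$. Along some increasing sequence $j_i$ they converge to a nonzero element of $\Sigma\cap\pi\cR$. By minimality of the rank, this limit is invertible in the algebra $\pi\cR$, whose unit is $\pi$. Therefore the successive quotients
\[
L^{j_{i+1}-j_i}A^{q_{j_{i+1}}-q_{j_i}}\in\Sigma
\]
converge to $\pi$. So $\pi\in\Sigma$.

\emph{Reducible case.} We have $V=\bigoplus_iV_i$, where $V_i=V\cap U_i$. Among the indices with $V_i\neq0$, choose $i_0$ so that $a_{i_0}(n)$ is maximal for all large $n$, and let $I$ be its block. Put $B_n=C_nA^{-a_{i_0}(n)}$. For $i\in I$, the integer $b_i:=a_i(n)-a_{i_0}(n)$ does not depend on $n$, and $b_i\leq0$ if $V_i\neq0$. Hence $B_n|_V\to L$, where $L$ equals $A^{b_i}$ on $V_i$ for $i\in I$ and vanishes on the other $V_i$. The powers $L^j$ converge to the projection $\pi$ onto the sum of those $V_i$ with $i\in I$ and $b_i=0$. This sum contains $V_{i_0}$, so $\pi\neq0$.

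For $i\notin I$ we have $|a_i(n)-a_{i_0}(n)|\to\infty$. A nontrivial character of $\Theta_I$ is given by a linear form which is nonzero on one of these $U_i$, and no nonzero linear form on $U_i$ is periodic under $A$. So Lemma~\ref{lem:weyl} applies to $B_n|_{\Theta_I}$.

Write $\bar x$ for the image of $x$ in $\T^d/\Theta_I$. All the maps $x\mapsto B_nx+p$ induce the same affine bijection $\zeta$ of this quotient. If $\bar y=\zeta(\bar x)$ and $y_0$ is a limit point of $B_nx+p$, then $y-y_0\in\Theta_I$. As in the first case, we obtain $(x,y,L)\in\cS$. By Lemma~\ref{lem:triples}(a),
\[
(x,y,L^j)\in\cS\quad\text{whenever } j\geq1\text{ and }\bar y=\zeta^j(\bar x).
\]
Since $p$ is a torsion point, every torsion point $\bar x$ is periodic under $\zeta$. Letting $j\to\infty$ through multiples of its period, we get $(x,x+\theta,\pi)\in\cS$ for all $\theta\in\Theta_I$. Such points $x$ are dense and $\cS$ is closed, so this holds for all $x$.
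\end{proof}

\begin{lemma}
\label{lem:splitting}
Let $V'=\pi V$ and $V''=\ker\pi$. Then $V'$ is admissible, and the translations by elements of $\Theta$ are uniformly smooth along $W_{V'}$. If $V''\neq0$, then $V''$ is admissible and $TW_V=TW_{V'}\oplus TW_{V''}$.
\end{lemma}

\begin{proof}
We use H.~Cartan's linearization of a retraction. Let $\iota_x$ be charts for $W_V$. By Lemma~\ref{lem:triples}(b), the map $\rho:=\iota_x^{-1}\circ\Phi^\pi_{x,x}\circ\iota_x$ is defined on a ball about $0$ of radius independent of $x$, with uniformly bounded derivatives of each order. It satisfies $\rho(0)=0$ and $\rho\circ\rho=\rho$, so $P:=D\rho(0)$ is a projection. Put
\[
\Lambda(a):=P\rho(a)+(1-P)\big(a-\rho(a)\big).
\]
Then $D\Lambda(0)=1$ and $\Lambda\circ\rho=P\circ\Lambda$. By the inverse function theorem, $\Lambda$ is invertible on a ball of uniform size, with uniform bounds.

Inside $x+V$, the coset $x+V'$ is the fixed point set of $\Phi^\pi_{x,x}$, and $x+V''$ is the preimage of $x$. In the parametrization $\iota_x\circ\Lambda^{-1}$ they therefore correspond, near $x$, to the image and the kernel of $P$. Restricting this parametrization to balls of a fixed radius in these two subspaces and rescaling, we obtain charts for $W_{V'}$ and $W_{V''}$ with complementary tangent spaces.

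Finally, on $x+V'$ the translation by $\theta\in\Theta$ coincides with $\Phi^\pi_{x,x+\theta}$. These maps are uniformly smooth by Lemma~\ref{lem:triples}(b).
\end{proof}

\subsection{Proof of Proposition~\ref{pro:recurrence}}
\label{sec:endproof}

Apply Lemmas~\ref{lem:idempotent} and~\ref{lem:splitting} to $V=E^u$, then to $V''$, and so on. We obtain a decomposition $E^u=V^1\oplus\dots\oplus V^l$ in which every $V^j$ and every tail $V^j\oplus\dots\oplus V^l$ is admissible. Replacing $A$ and $f_n$ by their inverses, which does not change the blocks, we decompose $E^s$ in the same way. Call the summands of these two decompositions \emph{pieces}. By repeated use of Lemma~\ref{lem:journe}, a family of continuous maps of $M$ which is uniformly smooth along the foliation of every piece is uniformly smooth on $M$.

\emph{Irreducible case.} By Lemma~\ref{lem:splitting}, the family of all translations is uniformly smooth on $M$. Given a character $\chi$, choose a smooth function $\psi\colon M\to\C$ uniformly close to $\chi$, so that $c:=\int\psi\bar\chi\,d\theta\neq0$, where $d\theta$ is Haar measure. The identity
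\[
c\,\chi(x)=\int\psi(x+\theta)\,\overline{\chi(\theta)}\,d\theta
\]
shows that $\chi$ is smooth on $M$. Hence the identity map from $M$ to the standard torus is smooth. It commutes with translations, which are diffeomorphisms on both sides, so it has constant rank. Being bijective, it is a diffeomorphism. In particular, \eqref{eq:goal} holds.

\emph{Reducible case.} Let $T=C_m^{-1}C_n$, and consider a piece $V'\subset U_I$. By the definition of blocks, $a:=a_i(n)-a_i(m)$ is the same for all $i\in I$. So $T-A^a$ is an integer matrix with image in $\bigoplus_{i\notin I}U_i$, and it maps $\T^d$ into $\Theta_I$. For $v\in V'$ we have
\[
T(x+v)=A^a(x+v)+(T-A^a)x.
\]
Thus, on each leaf of $W_{V'}$, the map $T$ is $A^a$ followed by a translation by an element of $\Theta_I$. By Lemma~\ref{lem:splitting}, $T$ is uniformly smooth along $W_{V'}$. This is true for every piece, so \eqref{eq:goal} holds.

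In both cases, \eqref{eq:affine} and \eqref{eq:goal} show that
\[
S_nS_m^{-1}=h_n\circ C_n^{-1}C_m\circ h_m^{-1}
\]
is a diffeomorphism. It conjugates $f_m$ to $f_n$. Fix $m$ in our subsequence and let $n\to\infty$. Then $f_n\to f$ and $S_nS_m^{-1}\to S_m^{-1}$ uniformly, so $S_m$ is a diffeomorphism by Proposition~\ref{pro:closed}. \qed

\subsection{Proof of Theorem~\ref{thm:dichotomy}(i)}

Let $\mathcal O$ be the orbit of $f\in\An_A$ under conjugation by the diffeomorphisms with linear part in $\Gamma$. By Proposition~\ref{pro:recurrence}, there is an open neighborhood $\cU$ of $f$ such that $S_g$ is a diffeomorphism for every $g\in\mathcal O\cap\cU$. Conversely, if $S_g$ is a diffeomorphism, then $g\in\mathcal O$. So
\[
\mathcal O\cap\cU=\{g\in\cU:S_g\in\Diff(\T^d)\},
\]
and this set is closed in $\cU$ by Proposition~\ref{pro:closed}. The same is true near every point of $\mathcal O$. Hence $\mathcal O$ is locally closed, and in particular $G_\delta$.

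The smooth conjugacy classes in $\An_A$ are the orbits of the group of diffeomorphisms with linear part in $Z(A)$. Since $\Gamma$ has finite index, each of them is a finite union of sets $\mathcal O$, and so is $G_\delta$. Lemma~\ref{lem:effros} provides the invariant. \qed

\begin{remark}
If all the $C_n$ are the identity, then \eqref{eq:goal} is trivial and tameness is not needed. The same proof therefore shows that, for every hyperbolic $A$, conjugacy on $\An_A$ by diffeomorphisms \emph{homotopic to the identity} has a complete lower semicontinuous invariant.
\end{remark}

\section{Constructing Unclassifiable Families in the Remaining Cases}
\label{sec:wild}

In this section we prove Theorem~\ref{thm:dichotomy}(ii) and deduce Theorem~\ref{thm:dimension}. The skew products below, and the series which conjugates them, are of the kind used in \cite{Llave} and \cite[\S\S2--3]{Gogolev}. Our concern is the action of $Z(A)$ on their parameters.

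\subsection{A family with countable classes}

Let $\mathcal N\subset\An_A$ be a neighborhood of $A$. Suppose that we are given a nonzero proper rational $A$-invariant subspace $U\subset\R^d$ and a vector $e\in\R^d$. The restriction $A|_U$ is hyperbolic and preserves a lattice, so it has an eigenvalue $\lambda$ with $|\lambda|>1$. Let $\F=\R$ if $\lambda$ is real and $\F=\C$ otherwise, and let $v\in U\otimes\F$ be a corresponding eigenvector. The real-linear map $t\mapsto\re(tv)$ from $\F$ to $U$ is injective.

Choose a nonzero $\kappa\in\Z^d$ orthogonal to $U$, and put $\varphi(x)=\cos(2\pi\,\kappa\cdot x)$. For $\eps\in\R$ and $t\in\F$, consider the real-analytic map
\[
F_{\eps,t}(x)=Ax+\varphi(x)\big(\eps e+\re(tv)\big).
\]
There is $\delta>0$ such that $F_{\eps,t}\in\mathcal N$ whenever $|\eps|,|t|<\delta$. Define
\[
u_\eps=-\sum_{j\geq0}\lambda^{-j-1}\,\varphi\circ F_{\eps,0}^j,
\qquad
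\Psi_{\eps,t}(x)=x+\re\big(t\,u_\eps(x)\,v\big).
\]
The function $u_\eps$ is continuous, depends continuously on $\eps$ in the uniform norm, and satisfies $u_\eps\circ F_{\eps,0}=\lambda u_\eps+\varphi$. It is invariant under translations by $U$, because $F_{\eps,t}(x+w)=F_{\eps,t}(x)+Aw$ for $w\in U$. It follows that
\begin{equation}
\label{eq:psi}
\Psi_{\eps,t}\circ\Psi_{\eps,s}=\Psi_{\eps,t+s},
\qquad
\Psi_{\eps,t}\circ F_{\eps,0}=F_{\eps,t}\circ\Psi_{\eps,t}.
\end{equation}
For $t\neq0$, the homeomorphism $\Psi_{\eps,t}$ is a diffeomorphism if and only if $u_\eps$ is smooth.

\begin{lemma}
\label{lem:family}
If $|\eps|$ is small enough, then for each $|s|<\delta$ there are only countably many $|t|<\delta$ with $F_{\eps,t}\sim F_{\eps,s}$.
\end{lemma}

\begin{proof}
The frequencies $\pm(A^{\top})^j\kappa$, $j\geq0$, are distinct. They grow exponentially, since a nonzero integer vector cannot lie in the stable space of $A^\top$. The corresponding Fourier coefficients of $u_0$ have modulus $|\lambda|^{-j-1}/2$. So they do not decay faster than every power of the frequency, and $u_0$ is not smooth.

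Suppose that $u_{\eps_n}$ is smooth for some sequence $\eps_n\to0$, and fix $0<|t|<\delta$. Proposition~\ref{pro:closed}, applied to $\Psi_{\eps_n,t}\to\Psi_{0,t}$, shows that $u_0$ is smooth, a contradiction. Hence $u_\eps$ is not smooth for any small $\eps$.

By \eqref{eq:psi}, a smooth conjugacy from $F_{\eps,s}$ to $F_{\eps,t}$ has the form $\Psi_{\eps,t}\,z\,\Psi_{\eps,s}^{-1}$, where $z$ is one of the countably many homeomorphisms commuting with $F_{\eps,0}$. If the same $z$ serves for $t$ and $t'$, then $\Psi_{\eps,t-t'}$ is a diffeomorphism, and so $t=t'$.
\end{proof}

Once $U$, $v$ and $e$ have been chosen, we fix such an $\eps>0$ and write $f_t=F_{\eps,t}$.

\subsection{Proof of Theorem~\ref{thm:dichotomy}(ii)}

Every eigenvalue of $A$ is a unit of infinite order. So if $A$ is not tame, we are in one of the following two cases.

\emph{Case 1: the characteristic polynomial has a repeated factor.} Then $A$ commutes with a nonzero nilpotent rational matrix. If $A$ is not semisimple, we take its nilpotent part. If it is, then $\Q^d$ has two isomorphic simple summands, and we take an isomorphism from the first to the second, extended by zero on the other summands. Passing to a power and a multiple, we get a nonzero integer matrix $N$ with $NA=AN$ and $N^2=0$.

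Take $U=N\R^d$, and choose $e$ with $Ne=\re v$. For $j\in\Z$, the matrix $C=1+A^jN$ belongs to $Z(A)$, with inverse $1-A^jN$. It acts trivially on $U$ and on $\R^d/U$, and $Ce=e+\re(\lambda^jv)$. Therefore $\varphi\circ C^{-1}=\varphi$ and
\[
Cf_tC^{-1}=f_{t+\eps\lambda^j}.
\]
Let $\mathbb G$ be the additive group $\F$, and let $\Delta$ be the subgroup generated by the numbers $\eps\lambda^j$, $j\in\Z$. It is not discrete, because $\lambda^j\to0$ as $j\to-\infty$.

\emph{Case 2: the characteristic polynomial is reducible and has no repeated factor, and some irreducible factor $Q$ defines a field of unit rank at least two.} Take $U=\ker Q(A)$ and $e=0$. We have $\Q[A]=K\times K'$, where $K=\Q(\lambda)\subset\F$ and $K'$ is a product of number fields. The units of the order $\Z[A]$ have finite index in the units of the maximal order. Hence the units $\nu$ of $K$ for which $(\nu,1)\in\Z[A]^\times$ form a group $\Delta$ of rank at least two. The matrix $C\in Z(A)$ given by $(\nu,1)$ acts trivially on $\R^d/U$, and $Cv=\nu v$. Therefore
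\[
Cf_tC^{-1}=f_{\nu t}.
\]
Let $\mathbb G$ be the multiplicative group $\F^\times$. It is the product of $\R$ and a compact group, so its discrete subgroups have rank at most one. Thus $\Delta$ is not discrete.

In both cases, $\Delta$ is a non-discrete subgroup of $\mathbb G$, and $f_t\sim f_s$ whenever $t$ and $s$ lie in $\Omega:=\{0<|t|<\delta\}$ and in the same coset of $\Delta$. Let $X$ be a nonempty intersection of $\Omega$ with a coset of the closure $\overline\Delta$. It is a Polish space without isolated points.

Suppose that $J$ is a complete numerical invariant on $\{f_t:t\in\Omega\}$. For $a\in\Q$, consider the Borel set $X_a=\{t\in X:J(f_t)<a\}$. Given two nonempty open subsets of $X$, some element of $\Delta$ carries a nonempty open part of the first into the second, and it preserves membership in $X_a$. So $X_a$ cannot be comeager in one of them and meager in the other. By the Baire property, $X_a$ is meager or comeager in $X$. Since this holds for all $a\in\Q$, the function $t\mapsto J(f_t)$ is constant on a comeager subset of $X$. That subset is uncountable, which contradicts Lemma~\ref{lem:family}. \qed

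\subsection{Proof of Theorem~\ref{thm:dimension}}

If $\dim M\leq3$, we may assume by (t4) that $M=\T^d$ with $d\in\{2,3\}$. A hyperbolic matrix in $\GL_d(\Z)$ has no rational eigenvalue, so in these dimensions it is irreducible, and hence tame. By \S\ref{sec:tame}, each smooth conjugacy class meets each of the disjoint open sets $\An_A$ in a $G_\delta$ set. So the class is $G_\delta$, and Lemma~\ref{lem:effros} applies.

For each $d\geq4$ there is a hyperbolic matrix which is not tame. Let $B$ be as in \S\ref{sec:main}. For $d=4$, take $B\oplus B$. For $d\geq6$, take $B'\oplus B\oplus B$, with $B'\in\GL_{d-4}(\Z)$ hyperbolic. For $d=5$, take the direct sum of $B$ and the companion matrix of $x^3-3x+1$; this polynomial is irreducible and has three real roots, so its field has unit rank two. By Theorem~\ref{thm:dichotomy}(ii), $\An(\T^d)$ has no complete numerical invariant. Since $\sim$ is Borel by \S\ref{sec:countable}, the assertion about $E_0$ follows from (b2). \qed

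\section{Ruling Out Hyperfiniteness}
\label{sec:hyperfinite}

It remains to prove the second assertion of Theorem~\ref{thm:countable}. Let $d\geq6$, let $B'\in\GL_{d-4}(\Z)$ be hyperbolic, and let $B,\lambda,w$ be as in \S\ref{sec:main}. Define maps $\varphi,u\colon\T^{d-4}\to\R^2$ by
\[
\varphi(x)=(\cos2\pi x_1,\ \cos4\pi x_1),\qquad
u=-\sum_{j\geq0}\lambda^{-j-1}\varphi\circ(B')^j.
\]
As in Lemma~\ref{lem:family}, neither component of $u$ is smooth. The frequencies of the first component are primitive vectors, and those of the second are not. So no nontrivial linear combination of the components is smooth.

For a real $2\times2$ matrix $T$, define maps of $\T^{d-4}\times\T^2\times\T^2$ by
\begin{align*}
f_T(x,y_1,y_2)&=\big(B'x,\ By_1+(T\varphi(x))_1w,\ By_2+(T\varphi(x))_2w\big),\\
\Psi_T(x,y_1,y_2)&=\big(x,\ y_1+(Tu(x))_1w,\ y_2+(Tu(x))_2w\big).
\end{align*}
The derivative of the diffeomorphism $f_T$ is block triangular, with constant hyperbolic diagonal blocks. Rescaling the metric in the $y$ directions makes the off-diagonal block as small as we wish, so $f_T$ is Anosov. We have $\Psi_Tf_0=f_T\Psi_T$ and $\Psi_T\Psi_{T'}=\Psi_{T+T'}$, and $\Psi_T$ is smooth only for $T=0$. By the last paragraph of the proof of Lemma~\ref{lem:family}, the Borel equivalence relation
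\[
T\,E\,T'\iff f_T\sim f_{T'}
\]
on $\SL_2(\R)$ has countable classes.

Through the ring isomorphism $\Z[\lambda]\cong\Z[B]$, each $\gamma\in\SL_2(\Z[\lambda])$ defines an automorphism of $\T^2\times\T^2$ commuting with $B\oplus B$. For $a\in\R^2$, it sends $(a_1w,a_2w)$ to $((\gamma a)_1w,(\gamma a)_2w)$. Its product with the identity of $\T^{d-4}$ therefore conjugates $f_T$ to $f_{\gamma T}$. So $E$ contains the orbit relation of $\SL_2(\Z[\lambda])$ acting by left translations.

Since $\Z[\lambda]$ is dense in $\R$, the closure of this group contains all upper and lower triangular unipotent matrices, and so is $\SL_2(\R)$. By (b3) and (b4), $E$ is not Borel reducible to $E_0$. The map $T\mapsto f_T$ is a continuous reduction of $E$ to smooth conjugacy on $\An(\T^d)$, so the latter is not Borel reducible to $E_0$ either. \qed

\end{document}
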